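\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{prob}{Problem}

\newcommand{\To}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On fragmentability and G\^ateaux smooth bump functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{fragmentability; G\^ateaux smooth bump; partition of unity; weak Asplund space; compact line}
\subjclass[2020]{46B26, 46G05, 46E15, 54F05}

\begin{abstract}
We prove that a Banach space has a G\^ateaux smooth bump function if and only if its dual ball is weak$^\ast$ fragmentable. The bump can then be taken Lipschitz, and the space has G\^ateaux smooth partitions of unity. In particular, a compact space $K$ is fragmentable exactly when $C(K)$ has such a bump.
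\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real Banach space, and give its dual unit ball $B_{X^\ast}$ the weak$^\ast$ topology. We shall compare two conditions, one analytic and one topological.

\begin{itemize}
\item The space $X$ has a \emph{G\^ateaux smooth bump} if there is a continuous, everywhere G\^ateaux differentiable function $b:X\To\R$ whose support is nonempty and bounded.

\item A compact space $K$, such as $B_{X^\ast}$, is \emph{fragmentable} if it carries a metric $d$, possibly unrelated to its topology, for which every nonempty subset of $K$ has nonempty relatively open subsets of arbitrarily small $d$-diameter.
\end{itemize}

Fragmentability owes much of its importance to differentiability theory. When $B_{X^\ast}$ is fragmentable, $X$ is a \emph{weak Asplund space}: continuous convex functions on $X$ are G\^ateaux differentiable on residual sets, cf.\ \cite{Fabian}. Preiss, Phelps and Namioka \cite{PPN} proved that spaces with a G\^ateaux smooth norm are weak Asplund, and Ribarska \cite{Rib92} showed that their dual balls are fragmentable. The norm can be replaced by a \emph{Lipschitz} G\^ateaux smooth bump. This is due to Li and Shi \cite{LiShi} for the first conclusion and to Fosgerau \cite{Fosgerau} for the second; see also Kortezov \cite{Kortezov}.

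There is no way back to norms, since Haydon \cite{Hay90} found a scattered, hence fragmentable, compact $K$ such that $C(K)$ has no equivalent G\^ateaux smooth norm. He also constructed smooth bumps on all spaces built from trees, by means of the so-called Talagrand operators \cite{Hay96,Hay99}. As far as we know, it has remained open whether fragmentability of $B_{X^\ast}$ alone produces a bump, and whether the Lipschitz assumption above is needed.

For \emph{compact lines}, that is, compact linearly ordered spaces, Avil\'es, Mart\'inez-Cervantes, Plebanek and Todorcevic \cite{AMPT} proved that a fragmentable $K$ is Radon-Nikod\'ym compact, which amounts to $C(K)$ being Asplund generated. This fails for general compacta \cite{OSV}. So one may also ask which analytic property of $C(K)$ expresses fragmentability of an arbitrary $K$.

In this note we answer these questions by proving that, for every Banach space,
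\begin{center}
\emph{$X$ has a G\^ateaux smooth bump if and only if $B_{X^\ast}$ is fragmentable.}
\end{center}
Moreover, the bump can be chosen Lipschitz, and $X$ then has G\^ateaux smooth partitions of unity (Theorem~\ref{main}). Earlier constructions of such partitions used further hypotheses, for instance a locally uniformly rotund norm with strictly convex dual norm \cite{Vanderwerff}; cf.\ \cite{DGZ,HJ}. It follows that every space with a G\^ateaux smooth bump is weak Asplund, that having such a bump passes to quotients, and that $C(K)$ has one precisely when $K$ is fragmentable.

The bump is obtained by smoothing support functions. We remove small pieces from a compact set of functionals one at a time, and record how much the support function drops at each step. These drops play the part of a Talagrand operator in Haydon's method \cite{Hay96}. They are neither linear nor smooth, but they enter with a small coefficient, and this allows us to smooth all the support functions at once by a fixed point argument. For the converse we use, as Kortezov did, a game of Kenderov and Moors \cite{KM}.

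\section{Preliminaries}

Subsets of $X^\ast$ always carry the weak$^\ast$ topology. For $A\subset B_{X^\ast}$ we write
$$\sigma_A(x)=\sup\{p(x):p\in A\},$$
with $\sigma_\emptyset=-\infty$. If $A\neq\emptyset$, then $\sigma_A$ is sublinear and $1$-Lipschitz. We put $t^+=\max(t,0)$.

Let $\cS$ be the class of locally Lipschitz functions $g:X\To\R$ that are everywhere G\^ateaux differentiable and whose derivative $g':X\To X^\ast$ is norm-to-weak$^\ast$ continuous. This class is stable under locally finite sums, and under composition with $C^1$ functions of finitely many real variables.

Given a Lipschitz function $g:X\To\R$ and $x,h\in X$, define
$$\osc(g;x,h)=\limsup_{y\to x,\ s\downarrow0}\frac{g(y+sh)-g(y)}{s}\ -\ \liminf_{y\to x,\ s\downarrow0}\frac{g(y+sh)-g(y)}{s}.$$

\begin{lem}\label{osc}
Let $g,g_1,\ldots,g_m$ be Lipschitz functions on $X$.
\begin{enumerate}[(a)]
\item If $g=\Phi(g_1,\ldots,g_m)$ near $x$, where $\Phi$ is of class $C^1$, then
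$$\osc(g;x,h)\leq\sum_{j=1}^m\big|\partial_j\Phi(g_1(x),\ldots,g_m(x))\big|\,\osc(g_j;x,h).$$
\item If $\osc(g;x,h)=0$ for all $x\in X$ and $\|h\|\leq1$, then $g\in\cS$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the mean value theorem, the difference quotient of $g$ is a linear combination of those of the $g_j$. The latter are bounded, and the coefficients tend to $\partial_j\Phi(g_1(x),\ldots,g_m(x))$ as $y\to x$, $s\downarrow0$.

(b) After rescaling, the quotients have a limit $D(x,h)$ as $y\to x$, $s\downarrow 0$, for every $h$. It is positively homogeneous in $h$. It is also additive, because
$$g(y+sh+sk)-g(y)=\big(g(y+sh+sk)-g(y+sh)\big)+\big(g(y+sh)-g(y)\big)$$
and $y+sh\to x$. Thus $D(x,\cdot)$ is a bounded linear functional, and it is the G\^ateaux derivative of $g$ at $x$. If $y$ is close to $x$, then $D(y,h)$ is a limit of quotients that are close to $D(x,h)$. Hence $D(\cdot,h)$ is continuous.
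\end{proof}

We need a smooth substitute for the supremum. Defining it by an implicit equation is a standard device, cf.\ \cite{DGZ,HJ}. Fix positive weights $(w_i)_{i\in I}$. For a family of reals $u=(u_i)_{i\in I}$ that is bounded above, let
\begin{equation}\label{M}
M(u)=\inf\Big\{r\in\R:\ \sum_{i\in I}\Big(\frac{(u_i-r)^+}{w_i}\Big)^2\leq1\Big\}.
\end{equation}

\begin{lem}\label{max}
\begin{enumerate}[(a)]
\item $u_j-w_j\leq M(u)\leq\sup_i u_i$ for every $j\in I$.
\item If $u_i\leq v_i+c$ for all $i$, then $M(u)\leq M(v)+c$.
\item Let $u_i:X\To\R$ be functions with a common Lipschitz constant and a finite pointwise supremum. Suppose that $x\in X$, $\gamma>0$, and that
$$J=\{i:u_i(x)>M(u(x))-\gamma\}$$
is finite. Then $M(u(y))=\Phi((u_i(y))_{i\in J})$ for $y$ near $x$, where $\Phi:\R^J\To\R$ is a $C^1$ function whose partial derivatives are nonnegative and add up to $1$.
\end{enumerate}
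\end{lem}

\begin{proof}
Parts (a) and (b) are immediate from (\ref{M}). In (c), the function $M\circ u$ is Lipschitz by (b). So for $y$ near $x$ we have $u_i(y)<M(u(y))-\gamma/2$ for all $i\notin J$. For $r$ near $M(u(y))$, the sum in (\ref{M}) therefore involves only indices in $J$. By continuity it equals $1$ at $r=M(u(y))$; in particular $J\neq\emptyset$.

For each $v\in\R^J$ the equation $\sum_{i\in J}((v_i-r)^+/w_i)^2=1$ has exactly one solution $r=\Phi(v)$, and the derivative of the left side with respect to $r$ is negative there. By the implicit function theorem, $\Phi$ is $C^1$ and $\partial_i\Phi(v)$ is the number $(v_i-\Phi(v))^+/w_i^2$ divided by the sum of all these numbers.
\end{proof}

The following lemma is the form in which fragmentability will be used.

\begin{lem}\label{peel}
Let $F\subset B_{X^\ast}$ be a nonempty compact set fragmented by a metric $d$, and let $\eta>0$. There are an ordinal $\rho$, nonempty closed sets $H_\alpha\subset F$ of $d$-diameter less than $\eta$, and closed sets $F_{\alpha+1}\subset F$, for $\alpha<\rho$, such that the functions
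$$\Delta_\alpha=\sigma_{H_\alpha}-\sigma_{F_{\alpha+1}}:X\To(-\infty,\infty]$$
have the following properties at every $x\in X$:
\begin{enumerate}[(a)]
\item for each $\delta>0$, the set $\{\alpha:\Delta_\alpha(x)>\delta\}$ is finite;
\item there is $\alpha$ with $\sigma_{H_\alpha}(x)=\sigma_F(x)$ and $\Delta_\alpha(x)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $F_0=F$. If $F_\alpha\neq\emptyset$, it has a nonempty relatively open subset of $d$-diameter less than $\eta$. By regularity, this subset contains the closure $H_\alpha$ of some nonempty relatively open $U_\alpha\subset F_\alpha$. Let $F_{\alpha+1}=F_\alpha\setminus U_\alpha$, take intersections at limit stages, and stop at the first $\rho$ with $F_\rho=\emptyset$.

For $\alpha<\rho$ the numbers $\sigma_{F_\alpha}(x)$ are nonincreasing and lie in $[-\|x\|,\|x\|]$. Since $\Delta_\alpha(x)\leq\sigma_{F_\alpha}(x)-\sigma_{F_{\alpha+1}}(x)$, this gives (a).

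For (b), consider the nonempty compact set $E=\{p\in F:p(x)=\sigma_F(x)\}$. By compactness, the first ordinal $\beta$ with $E\cap F_\beta=\emptyset$ is a successor $\alpha+1$. Then $E$ meets $H_\alpha$ and misses the compact set $F_{\alpha+1}$, as required.
\end{proof}

Finally, we recall the \emph{fragmenting game} on a topological space $K$. Two players build a sequence of nonempty sets
$$K\supset A_1\supset B_1\supset A_2\supset B_2\supset\ldots$$
Player I chooses the sets $A_n$, and player II chooses $B_n$ relatively open in $A_n$. Player II wins if $\bigcap_nB_n$ has at most one point. Kenderov and Moors \cite{KM} proved that $K$ is fragmentable if and only if player II has a winning strategy.

\section{The main result}

We begin by smoothing the support function of a fragmentable set. The characterization follows in Theorem~\ref{main}.

\begin{thm}\label{smoothing}
Let $K\subset B_{X^\ast}$ be a nonempty fragmentable compact set and let $0<\eta\leq1$. Then there is a $(1+4\eta)$-Lipschitz function $g\in\cS$ with $\sigma_K\leq g\leq\sigma_K+\eta$.
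\end{thm}

\begin{proof}
Fix a metric $d$ that fragments $K$. Let $P$ be the set of all pairs $(F,\eta)$, where $F$ is a nonempty closed subset of $K$ and $0<\eta\leq1$. We shall treat all these pairs together. Let $\cG$ be the set of families $g=(g_{F,\eta})_{(F,\eta)\in P}$ of real functions on $X$ such that
\begin{gather}
\sigma_F\leq g_{F,\eta}\leq\sigma_F+\eta,\label{close}\\
g_{F,\eta}(x+h)-g_{F,\eta}(x)\leq\sigma_F(h)+4\eta\|h\|\qquad(x,h\in X).\label{slope}
\end{gather}
By (\ref{slope}), $g_{F,\eta}$ is $(1+4\eta)$-Lipschitz. The set $\cG$ contains the family $g_{F,\eta}=\sigma_F$, and it is complete for the metric
$$D(g,\tilde g)=\sup_{(F,\eta)\in P}\ \eta^{-1}\|g_{F,\eta}-\tilde g_{F,\eta}\|_\infty\leq1.$$

We define a map $T$ on $\cG$. Fix a $C^1$ function $\theta:\R\To[0,1]$ with $0\leq\theta'\leq1$, which is $0$ on $(-\infty,1]$ and $1$ on $[3,\infty)$. For each $(F,\eta)\in P$ choose, once and for all, sets $H_\alpha$ and $F_{\alpha+1}$ ($\alpha<\rho$) as in Lemma~\ref{peel}. Let $I$ be the set of pairs $i=(\alpha,\delta)$ with $\alpha<\rho$ and $\delta\in\{1,\frac12,\frac14,\ldots\}$. Given $g\in\cG$, put
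$$a_i=g_{H_\alpha,\,\eta\delta/8},\qquad b_i=g_{F_{\alpha+1},\,\eta\delta/8},$$
\begin{equation}\label{ui}
u_i=a_i+\eta\delta\Big(\theta\Big(\frac{a_i-b_i}{\delta}\Big)-\frac12\Big).
\end{equation}
If $F_{\alpha+1}=\emptyset$, we read (\ref{ui}) as $u_i=a_i+\eta\delta/2$, and all terms involving $b_i$ below are to be omitted. Using (\ref{M}) with the weights $w_i=\eta\delta/4$, define
$$(Tg)_{F,\eta}(x)=M\big((u_i(x))_{i\in I}\big).$$
The family $(u_i(x))$ is bounded above, since (\ref{close}) gives
\begin{equation}\label{upper}
u_i\leq\sigma_F+\tfrac58\eta\delta.
\end{equation}
\medskip

\noindent{\sc Claim 1.} $T$ is a contraction of $\cG$ into itself. Moreover, for every $x\in X$ there are a finite set $J\subset I$ and a function $\Phi$ as in Lemma~\ref{max}(c) such that $(Tg)_{F,\eta}=\Phi((u_i)_{i\in J})$ near $x$.
\medskip

{\em Proof of claim.} By (\ref{close}), $a_i-b_i$ differs from $\Delta_\alpha$ by at most $\delta/8$. Evaluating $\theta$ accordingly, we obtain
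\begin{align}
\Delta_\alpha(x)\leq\delta/2\quad&\Longrightarrow\quad u_i(x)=a_i(x)-\eta\delta/2<\sigma_F(x),\label{low}\\
\Delta_\alpha(x)\geq4\delta\quad&\Longrightarrow\quad u_i(x)=a_i(x)+\eta\delta/2\geq\sigma_{H_\alpha}(x)+\eta\delta/2.\label{high}
\end{align}
Given $x$, take $\alpha$ from Lemma~\ref{peel}(b), and $\delta$ with $4\delta\leq\Delta_\alpha(x)$. Lemma~\ref{max}(a), together with (\ref{high}) and (\ref{upper}), shows that
\begin{equation}\label{strict}
\sigma_F(x)<(Tg)_{F,\eta}(x)\leq\sigma_F(x)+\eta.
\end{equation}
Thus $Tg$ satisfies (\ref{close}).

The functions $a_i$ and $b_i$ are $\frac32$-Lipschitz, so the second summand of (\ref{ui}) is $3\eta$-Lipschitz. As $H_\alpha\subset F$, it follows that
$$u_i(x+h)-u_i(x)\leq\sigma_F(h)+\tfrac12\eta\|h\|+3\eta\|h\|.$$
By Lemma~\ref{max}(b), $Tg$ satisfies (\ref{slope}). Hence $Tg\in\cG$.

As a function of $a_i$ and $b_i$, the expression (\ref{ui}) has partial derivatives of absolute value at most $1+\eta$ and $\eta$, respectively. Replacing $g$ by $\tilde g$ therefore changes each $u_i$ by at most $(1+2\eta)\frac{\eta}{8}D(g,\tilde g)$. Lemma~\ref{max}(b) yields $D(Tg,T\tilde g)\leq\frac38D(g,\tilde g)$.

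For the last assertion, write $(Tg)_{F,\eta}(x)=\sigma_F(x)+2\gamma$, where $\gamma>0$ by (\ref{strict}). Suppose that $u_i(x)>\sigma_F(x)+\gamma$, with $i=(\alpha,\delta)$. Then $\delta>\gamma$ by (\ref{upper}), and $\Delta_\alpha(x)>\delta/2$ by (\ref{low}). By Lemma~\ref{peel}(a) there are only finitely many such $i$. The $u_i$ have a common Lipschitz constant, so Lemma~\ref{max}(c) applies. The claim is proved.
\medskip

From now on, $g$ is the fixed point of $T$. It remains to see that its members belong to $\cS$. Fix $x,h\in X$ with $\|h\|\leq1$, and abbreviate $\osc(\,\cdot\,;x,h)$ to $\osc$. By Claim~1 and Lemma~\ref{osc}(a), for every $(F,\eta)\in P$ there is an index $i$ such that
\begin{equation}\label{rec}
\osc(g_{F,\eta})\leq\osc(u_i)\leq(1+\eta)\osc(a_i)+\eta\osc(b_i).
\end{equation}
\medskip

\noindent{\sc Claim 2.} $\osc(g_{F,\eta})\leq7\eta$ for all $(F,\eta)\in P$.
\medskip

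{\em Proof of claim.} Both $\osc(a_i)$ and $\osc(b_i)$ are at most $3$, so (\ref{rec}) implies $\osc(g_{F,\eta})\leq\osc(a_i)+6\eta$. We apply this repeatedly, starting from $(E_0,\eta_0)=(F,\eta)$. We get pairs $(E_n,\eta_n)\in P$ such that $E_{n+1}\subset E_n$, the $d$-diameter of $E_{n+1}$ is less than $\eta_n$, $\eta_{n+1}\leq\eta_n/8$, and
$$\osc(g_{E_n,\eta_n})\leq\osc(g_{E_{n+1},\eta_{n+1}})+6\eta_n.$$
Summing these inequalities and using (\ref{slope}) for $h$ and $-h$, we find
$$\osc(g_{F,\eta})\leq7\eta+\osc(g_{E_n,\eta_n})\leq7\eta+\sigma_{E_n}(h)+\sigma_{E_n}(-h)+8\eta_n.$$
The compact sets $E_n$ decrease and their $d$-diameters tend to $0$, so their intersection is a single point $p$. By compactness, $\sigma_{E_n}(\pm h)\to\pm p(h)$. Letting $n\to\infty$ proves the claim.
\medskip

Now the number $\lambda=\sup\{\eta^{-1}\osc(g_{F,\eta}):(F,\eta)\in P\}$ is finite. Going back to (\ref{rec}), we see that
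$$\osc(g_{F,\eta})\leq(1+2\eta)\,\lambda\,\frac{\eta}{8}\leq\frac38\lambda\eta$$
for every $(F,\eta)\in P$. Hence $\lambda\leq\frac38\lambda$, that is, $\lambda=0$. Since $x$ and $h$ were arbitrary, Lemma~\ref{osc}(b) shows that $g_{K,\eta}\in\cS$, and this is the desired function.
\end{proof}

\begin{thm}\label{main}
For a Banach space $X$, the following are equivalent:
\begin{enumerate}[(i)]
\item $B_{X^\ast}$ is fragmentable;
\item $X$ has a Lipschitz G\^ateaux smooth bump whose derivative is norm-to-weak$^\ast$ continuous;
\item every open cover of $X$ has a subordinate locally finite partition of unity consisting of functions from $\cS$;
\item $X$ has a G\^ateaux smooth bump.
\end{enumerate}
\end{thm}

\begin{proof}
$[(i)\Rightarrow(ii)]$ Theorem~\ref{smoothing}, applied to $K=B_{X^\ast}$, gives a Lipschitz $g\in\cS$ with $\|x\|\leq g(x)\leq\|x\|+1$. Compose it with a $C^1$ function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.
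\medskip

\noindent$[(i)\Rightarrow(iii)]$ Following Toru\'nczyk \cite{Torunczyk}, we first look for a $\sigma$-discrete base made of cozero sets of smooth functions. A family of functions will be called \emph{discrete} if their cozero sets form a discrete family, and \emph{$\sigma$-discrete} if it is a countable union of discrete families. Let $\chi(t)=(t^+)^2$.

For a closed subspace $Y\subset X$, the function $\dist(\cdot,Y)$ is the support function of $B_{X^\ast}\cap Y^\perp$. By Theorem~\ref{smoothing}, it can be uniformly approximated from above by members of $\cS$.
\medskip

\noindent{\sc Claim.} Let $r>0$ and let $Y$ be a closed subspace of $X$. There is a $\sigma$-discrete family of nonnegative functions in $\cS$ whose cozero sets have diameter at most $4r$ and cover $\{x:\dist(x,Y)<r\}$.
\medskip

{\em Proof of claim.} We argue by induction on the density of $Y$. If $Y$ is separable, take $g\in\cS$ with $\|\cdot\|\leq g\leq\|\cdot\|+r$, and use the functions $x\mapsto\chi(2r-g(x-y))$, where $y$ runs over a countable dense subset of $Y$.

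Otherwise, let $\kappa$ be the density of $Y$ and let $\{y_\beta:\beta<\kappa\}$ be dense in $Y$. For $\alpha<\kappa$, let $Y_\alpha$ be the closed span of $\{y_\beta:\beta<\alpha\}$ and put $d_\alpha=\dist(\cdot,Y_\alpha)$. By the inductive hypothesis, $Y_\alpha$ has a family $\bigcup_m\cK_{\alpha,m}$ as in the claim, with each $\cK_{\alpha,m}$ discrete. Choose $g_{\alpha,n}\in\cS$ with $d_\alpha\leq g_{\alpha,n}\leq d_\alpha+1/n$, and set
$$f_{\alpha,n}=\chi\big(g_{\alpha,n}-r+\tfrac1n\big)\,\chi\big(r-\tfrac3n-g_{\alpha+1,n}\big).$$
Where $f_{\alpha,n}>0$ we have $d_\alpha>r-2/n$ and $d_{\alpha+1}<r-3/n$. If $\alpha<\beta$, then $d_\beta\leq d_{\alpha+1}$, so the cozero sets of $f_{\alpha,n}$ and $f_{\beta,n}$ are at distance at least $1/n$. Consequently, for fixed $n$ and $m$, the family
$$\{f_{\alpha,n}\,k:\ \alpha<\kappa,\ k\in\cK_{\alpha+1,m}\}$$
is discrete. We take all these families, together with $\bigcup_m\cK_{0,m}$.

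If $\dist(x,Y)<r$, there is a least $\beta$ with $d_\beta(x)<r$. It is not a nonzero limit ordinal, because at such ordinals $d_\beta=\inf_{\alpha<\beta}d_\alpha$. If $\beta=0$, then $x$ is covered by $\bigcup_m\cK_{0,m}$. If $\beta=\alpha+1$, then $d_\alpha(x)\geq r>d_{\alpha+1}(x)$. So $f_{\alpha,n}(x)>0$ for large $n$, and $k(x)>0$ for some $k\in\bigcup_m\cK_{\alpha+1,m}$. The claim is proved.
\medskip

Given an open cover of $X$, apply the claim with $Y=X$ and $r=1,\frac12,\frac13,\ldots$, and keep only the functions whose support lies in a member of the cover. We obtain discrete families $\cK_1,\cK_2,\ldots$ whose cozero sets together cover $X$. Let $s_n\in\cS$ be the sum of $\cK_n$, and replace each $k\in\cK_n$ by
$$\tilde k=k\prod_{m<n}\chi(1-ns_m).$$
Fix $x$, and let $m$ be least with $s_m(x)>0$. Then $\tilde k(x)=k(x)>0$ for some $k\in\cK_m$. Also, $s_m>c$ on a neighbourhood of $x$ for some $c>0$, and there $\tilde k$ vanishes whenever $k\in\cK_n$ and $n>\max(m,1/c)$. Hence the functions $\tilde k$ form a locally finite family with positive sum. Dividing by this sum gives the partition of unity.
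\medskip

\noindent Each of $(ii)$ and $(iii)$ clearly implies $(iv)$.
\medskip

\noindent$[(iv)\Rightarrow(i)]$ Let $b$ be a G\^ateaux smooth bump. As in \cite{EL}, put $\varphi=b^{-2}$ where $b\neq0$, and $\varphi=\infty$ elsewhere. Then $\varphi$ is lower semicontinuous, and it is G\^ateaux differentiable on the nonempty bounded open set where it is finite.

Fix $\varepsilon>0$. We describe a strategy for player II in the fragmenting game on $B_{X^\ast}$ which forces $\bigcap_nB_n$ to have norm diameter at most $2\varepsilon$. Let $\varepsilon_n=2^{-n}\varepsilon$ and $\delta_n=4^{-n}$ for $n\geq1$. Suppose that $x_1,\ldots,x_{n-1}\in X$ have been chosen and that player I plays $A_n$. The function
$$\psi_n=\varphi+\sum_{k<n}\varepsilon_k\|\cdot-x_k\|-\sigma_{A_n}$$
has a finite infimum $m_n$. Player II picks $x_n$ with $\psi_n(x_n)<m_n+\delta_n$ and answers with
$$B_n=\{p\in A_n:p(x_n)>\sigma_{A_n}(x_n)-\delta_n\}.$$
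Since $A_{n+1}\subset B_n$, we have
$$\psi_{n+1}\geq\psi_n+\varepsilon_n\|\cdot-x_n\|,\qquad\psi_{n+1}(x_n)\leq\psi_n(x_n)+\delta_n.$$
It follows that $m_n\leq m_{n+1}\leq m_n+2\delta_n$, and that
$$\varepsilon_n\|x_{n+1}-x_n\|\leq\psi_{n+1}(x_{n+1})-m_n\leq3\delta_n.$$
So $m_n$ converges to some $m\in\R$, and $x_n$ converges to some $x\in X$.

Take any $p\in\bigcap_nB_n$ and consider the lower semicontinuous function
$$\psi=\varphi+\sum_{k}\varepsilon_k\|\cdot-x_k\|-p.$$
We have $\psi\geq\psi_n$ for all $n$, hence $\psi\geq m$. On the other hand,
$$\psi(x_n)\leq\psi_n(x_n)+\delta_n+\sum_{k\geq n}\varepsilon_k\|x_n-x_k\|\To m.$$
Thus $\psi$ attains its minimum at $x$. In particular $\varphi(x)<\infty$, and since the series defines an $\varepsilon$-Lipschitz function, $\|\varphi'(x)-p\|\leq\varepsilon$. The point $x$ does not depend on $p$, so $\bigcap_nB_n$ has diameter at most $2\varepsilon$.

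Finally, split the rounds of the game into infinite sets $N_1,N_2,\ldots$ The moves made in the rounds from $N_j$ form by themselves a play of the game, and in these rounds player II follows the above strategy with $\varepsilon=1/j$. Then $\bigcap_nB_n$ has diameter at most $2/j$ for every $j$, so player II wins. By the theorem of Kenderov and Moors, $B_{X^\ast}$ is fragmentable.
\end{proof}

\begin{cor}\label{CK}
A nonempty compact space $K$ is fragmentable if and only if $C(K)$ has a G\^ateaux smooth bump. For a compact line, this happens if and only if $K$ is Radon-Nikod\'ym compact.
\end{cor}

\begin{proof}
If $K$ is fragmentable, so is the set $\{\pm\delta_t:t\in K\}\subset B_{C(K)^\ast}$, which consists of two disjoint copies of $K$. Its support function is the norm of $C(K)$, and Theorem~\ref{smoothing} gives a bump as before. The converse follows from Theorem~\ref{main}, because $K$ embeds in $B_{C(K)^\ast}$. The last statement now follows from \cite{AMPT}, as Radon-Nikod\'ym compacta are fragmentable by definition.
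\end{proof}

\begin{cor}\label{consequences}
Suppose that $X$ has a G\^ateaux smooth bump. Then:
\begin{enumerate}[(a)]
\item $X$ is weak Asplund;
\item every continuous map from $X$ to a Banach space is a uniform limit of locally Lipschitz, G\^ateaux differentiable maps;
\item if $S:X\To Y$ is a bounded operator with dense range, then the Banach space $Y$ has a Lipschitz G\^ateaux smooth bump; in particular, so does every quotient of $X$;
\item $C(B_{X^\ast})$ has a Lipschitz G\^ateaux smooth bump.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{main}, $B_{X^\ast}$ is fragmentable. This implies (a), see \cite{Rib87,Fabian}, and it implies (d) by Corollary~\ref{CK} and Theorem~\ref{main}. Part (b) is the usual application of partitions of unity. For (c), the adjoint $S^\ast$ maps $B_{Y^\ast}$ homeomorphically into a multiple of $B_{X^\ast}$, so $B_{Y^\ast}$ is fragmentable.
\end{proof}

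\section{Final remarks}

Theorem~\ref{main} cannot be improved in either of the two obvious directions. By Haydon's example \cite{Hay90}, the bump cannot be replaced by a norm. Nor can one prove that every weak Asplund space has a bump: under an additional set-theoretic hypothesis, Kenderov, Moors and Sciffer \cite{KMS} found a weak Asplund space, of the form $C(K)$ for a compact line $K$, whose dual is not weak$^\ast$ fragmentable. By Theorem~\ref{main}, that space has no G\^ateaux smooth bump at all, Lipschitz or not.

The theorem also determines the scope of the G\^ateaux version of the variational principle of Deville, Godefroy and Zizler \cite{DGZvar}. They proved that if $X$ has a Lipschitz G\^ateaux smooth bump, then for every proper lower semicontinuous $f:X\To(-\infty,\infty]$ that is bounded below there is a G\^ateaux differentiable $g$, with arbitrarily small supremum norm and Lipschitz constant, such that $f+g$ attains its minimum. Conversely, as is well known, applying this statement to $f(x)=1/\|x\|$ gives a point $x_0\neq0$ with $g(x)\geq g(x_0)+1/(2\|x_0\|)$ whenever $\|x\|\geq2\|x_0\|$, and hence a bump. So the principle holds exactly when $B_{X^\ast}$ is fragmentable.

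Combining Theorem~\ref{main} and Corollary~\ref{CK} gives a new proof of Ribarska's theorem \cite{Rib87} that $B_{C(K)^\ast}$ is fragmentable whenever $K$ is. For zero-dimensional compact lines, the description in \cite{AMPT} makes the criterion purely order-theoretic: $C(K)$ has a G\^ateaux smooth bump if and only if the points of $K$ that have an immediate neighbour form a $\sigma$-scattered order.

Theorem~\ref{smoothing} almost preserves the Lipschitz constant of a support function, whereas the partitions of unity give no such control for general functions.

\begin{prob}
Suppose that $B_{X^\ast}$ is fragmentable. Is every $1$-Lipschitz function on $X$ a uniform limit of G\^ateaux differentiable functions with a common Lipschitz constant?
\end{prob}

Continuity of the bump was used only to make $\varphi$ lower semicontinuous, with an open domain. In infinite dimensions it does not follow from G\^ateaux differentiability, and this leaves a last question.

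\begin{prob}
Suppose that $X$ carries an everywhere G\^ateaux differentiable function, not assumed continuous, with nonempty bounded support. Must $B_{X^\ast}$ be fragmentable?
\end{prob}

\end{document}
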